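# Global Kolmogorov tori in the hierarchical many-body problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the spatial $(1+n)$-body problem with arbitrary masses, in the region where consecutive semi-major axes have ratio at most $\alpha$. We prove that quasi-periodic motions fill a fraction of this region which tends to one as $\alpha\to0$. Eccentricities and inclinations are unrestricted, and the convergence is uniform as the planetary masses tend to zero. This extends a theorem of Pinzari, which requires small masses, eccentricities below $0.6627\ldots$, limited inclinations and a super-exponential spacing. We also treat general spacings with separated time scales, hers included, and hierarchies of any shape. The proof adds the angular momenta in the order of the secular time scales, and then averages while measuring each component of the vector field against its own time scale.

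## 1. Background and results

Arnold [1] stated in 1963 that a planetary system with small masses has a positive measure set of quasi-periodic motions near the circular coplanar ones. He proved this for two planets in a plane, and Robutel [19] treated two planets in space. The general statement is due to Herman and Féjoz [8] and, with measure estimates, to Chierchia and Pinzari [3]. These proofs expand the averaged system at an elliptic equilibrium, so they need small eccentricities and inclinations.

The ratio of the semi-major axes offers a second small parameter. For three bodies, the leading (quadrupolar) term of the averaged interaction is integrable, as found by Lidov [16], Kozai [15] and Harrington [12]. KAM theory was applied in this regime by Jefferys and Moser [13], Féjoz [7] and Zhao [20]; see also [5]. Zhao allows arbitrary masses and covers almost all of the spatial secular phase space. The interest of the results below therefore lies in four or more bodies.

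For any number of planets, Pinzari treated the planar problem in [17] and the spatial problem in [18]. Theorem A of [18] is the closest earlier result. It gives quasi-periodic motions with density at least $1-(\log\alpha^{-1})^{\rm p}\sqrt\alpha$, under four restrictions:

- the eccentricities lie in a compact subinterval of $(0,\,0.6627\ldots)$;
- the inclinations are confined to a neighbourhood of the coplanar configuration;
- the planetary masses are smaller than a high power of $\alpha$;
- the spacing is
$$a_j/a_{j+1}\asymp\alpha^{(2^{n-j+1}-1)/3}.\tag{1.1}$$

Féjoz has announced further results in this direction (see [18, Ch. 1]), of which we know no published proof. Unstable orbits of the hierarchical four-body problem were found by Clarke, Féjoz and Guardia [4].

We remove the four restrictions. Fix $n\ge2$ and $m_0,\dots,m_n>0$. The bodies have masses $m_0,\mu m_1,\dots,\mu m_n$ with $0<\mu\le1$, so that $\mu=1$ is the case of arbitrary masses. The centre of mass is at rest, and $a_j,e_j$ are the osculating elements of the Jacobi vectors.

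A *Kolmogorov torus* is a real-analytic invariant torus of dimension $3n-1$, free of collisions, on which the flow is conjugate to a Diophantine linear flow. (The count $3n-2$ in [18] factors out the rotation about the total angular momentum.) For a region $\mathcal D$ of phase space, $\operatorname{dens}\mathcal D$ is the inner Liouville measure of the set of its points lying on Kolmogorov tori, divided by the measure of $\mathcal D$.

**Theorem A.** *Let $\mathcal D_\alpha$ be the set of all states whose orbits are ellipses with $a_n\le1$ and $a_j\le\alpha a_{j+1}$ for $j<n$. Then*
$$\lim_{\alpha\to0}\ \inf_{0<\mu\le1}\operatorname{dens}\mathcal D_\alpha=1 .$$

The measure of $\mathcal D_\alpha$ is concentrated on geometric spacings. To reach other spacings, consider the boxes $\mathcal D(\bar a)=\{\bar a_j\le a_j\le2\bar a_j,\ 1\le j\le n\}$ and put
$$\Omega_j=\bar a_j^{-3/2},\qquad \nu_j=\bar a_j^{3/2}\,\bar a_{j+1}^{-3},\qquad \rho_j=\bar a_{j-1}^{2}\,\bar a_j^{-7/2},\qquad \nu_n=\rho_1=0 .$$
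Up to constants, $\Omega_j$ is the mean motion of planet $j$. The numbers $\mu\nu_j$ and $\mu\rho_j$ are the rates of precession caused by its outer and inner neighbours. We call $j$ *quenched* if $\rho_j>\nu_j$, and *free* otherwise. Two numbers are *separated* if the smaller is at most $\epsilon$ times the larger.

**Theorem B.** *Given $N\ge2$ and $\eta>0$, there is $\epsilon_0>0$ such that $\operatorname{dens}\mathcal D(\bar a)\ge1-\eta$ whenever $\epsilon<\epsilon_0$, $0<\mu\le1$, and:*

- **(S1)** *$\epsilon^N\le\bar a_j/\bar a_{j+1}\le\epsilon^2$ for $j<n$;*
- **(S2)** *the $\nu_j$ are pairwise separated, and each $\nu_j$ is separated from $\rho_j$;*
- **(S3)** *if $\rho_{i+1}<\nu_{i+1}<\nu_i$, then $\mu\nu_i$ is separated from every $\Omega_k$ and every $\mu\rho_k$.*

The bodies need not be nested around a single centre. Place $1+n$ bodies at the leaves of a rooted binary tree. To each inner vertex $v$ attach the vector joining the barycentres of its two branches, with osculating semi-major axis $a_v$. Let $v^+$ be the parent of $v$.

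**Theorem C.** *For any fixed masses and any such tree, the density of the region $\{a_{\rm root}\le1,\ a_v\le\alpha a_{v^+}\}$ tends to $1$ as $\alpha\to0$.*

Three comments are in order.

First, the semi-major axes are almost constant on our tori, and so are the eccentricities of the quenched planets. The free planets follow Lidov–Kozai cycles, which may have large amplitude. In particular, for any number of bodies and any masses, the bounded motions have positive measure.

Second, two spacings satisfy (S1)–(S3) with $\epsilon=\alpha^{1/3}$, for every $\mu$.

- If $\bar a_j/\bar a_{j+1}\asymp\alpha$, then $\nu_{j+1}/\nu_j\asymp\alpha^{3/2}$ and $\nu_j/\rho_j\asymp\alpha$ for the non-zero rates. Only the innermost planet is free.
- For (1.1), $\nu_{j-1}/\nu_j\asymp\alpha^{1/2}$ for $1<j<n$. Only the outermost planet is quenched.

In both cases (S3) is empty. Thus Theorem B covers the spacing of [18] for all masses, eccentricities and inclinations. (The heliocentric elements used there differ from Jacobi's by $O(\mu)$.) In general, (S2) and (S3) exclude boundedly many slabs of width $O(|\log\epsilon|)$ in the variables $\log\bar a_j$.

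Third, two questions remain open. We do not recover the explicit rate of [18]: our proof gives a defect $O(\epsilon^c)$ on compact subsets of an open set of full measure, but only $o(1)$ globally. We also prove nothing about the excluded spacings. Numerical experiments show chaotic secular motion when $\nu_1\asymp\nu_2$ [9], so we do not expect the density to tend to one there.

The coordinates of Section 2 are Deprit's [6], with the angular momenta added in a different order, as in the bending flows of [14]. Differences of lengths of angular momenta serve as actions, as in [4]. The quenching of Lidov–Kozai cycles by an inner body is known in astronomy [9]. Multi-scale KAM theorems appear in [11, 18]. The new points are the choice of the order of addition, the componentwise estimate it yields (Lemma 3.1), and an averaging scheme that preserves this estimate (Theorem 4.1).

## 2. Kepler maps and the tree reduction

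In Sections 2–4, estimates hold on a fixed complex neighbourhood of a given compact subset of the coordinate domain. They may therefore be differentiated. Constants are independent of $\mu,\bar a,\epsilon$.

### 2.1. Adding two angular momenta

Let the Jacobi pair $(y_j,x_j)$ have Kepler Hamiltonian $|y_j|^2/2\mathfrak m_j-\mathfrak m_jM_j/|x_j|$. Put
$$L_j=\mathfrak m_j\sqrt{M_j\bar a_j},\qquad \Lambda_j=\sqrt{a_j/\bar a_j},\qquad G_j=\Lambda_j\sqrt{1-e_j^2},\qquad \xi_j=x_j/\bar a_j .$$
Let $\ell_j$ be the mean anomaly. Let $R_j\in SO(3)$ send the first axis to the direction of the pericentre, and the third axis $\mathbf k$ to the normal of the orbit. Then
$$\xi_j=R_j\big(\Lambda_j^2(\cos v_j-e_j),\ \Lambda_jG_j\sin v_j,\ 0\big),\qquad v_j-e_j\sin v_j=\ell_j.\tag{2.1}$$
This is real-analytic for $0<G_j<\Lambda_j$, hence holomorphic near every real compact set. The limit $0.6627\ldots$ concerns complex discs centred at $e=0$ and plays no role here.

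Write $\mathsf X,\mathsf Z$ for the rotations about the first and third axes. Identify $R^{-1}dR$ with a vector and put $\vartheta(R)=\mathbf k\cdot R^{-1}dR$. Then
$$\vartheta(AB)=B\mathbf k\cdot A^{-1}dA+\vartheta(B),\qquad \vartheta\big(\mathsf Z(h)\mathsf X(\iota)\mathsf Z(g)\big)=dg+\cos\iota\,dh .$$
Delaunay's theorem says that the symplectic form is the differential of $\sum_jL_j\big(\Lambda_jd\ell_j+G_j\vartheta(R_j)\big)$.

**Lemma 2.1.** *Let $t=L/L'$ be small. Given $(G,g,H,h)$ with $|H|<G$, and $(G'',R'')\in\mathbb R_+\times SO(3)$, define $G'=G''-tH$, an angle $\hat\iota\in(0,\pi)$ and a small angle $\iota'$ by*
$$\cos\hat\iota=\frac HG+t\,\frac{G^2-H^2}{2GG''},\qquad \sin\iota'=\frac{tG}{G'}\sin\hat\iota .$$
*Set*
$$R=R''\,\mathsf Z(h)\mathsf X(\hat\iota)\mathsf Z(g),\qquad R'=R''\,\mathsf Z(h)\mathsf X(-\iota')\mathsf Z(-h).\tag{2.2}$$
*The map $(G,g,H,h,G'',R'')\mapsto(G,R,G',R')$ is injective, and*
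$$LG\,\vartheta(R)+L'G'\vartheta(R')=L'G''\vartheta(R'')+L(G\,dg+H\,dh).$$

*Proof.* The angles $\hat\iota,\iota'$ are adjacent to the side $G''$ in the triangle with sides $tG,G',G''$. Hence
$$LG\,R\mathbf k+L'G'R'\mathbf k=L'G''R''\mathbf k .$$
With $A=R''\mathsf Z(h)$, the product rule for $\vartheta$ turns the left side of the claimed identity into
$$L'G''\vartheta(A)+LG\,dg-L'G'dh .$$
Now use $\vartheta(A)=\vartheta(R'')+dh$ and $L'(G''-G')=LH$. For injectivity, the two angular momenta determine $G''$, $H$ and the first and third columns of $A$. Then (2.2) determines $g,h,R''$. ∎

We call the factors following $R''$ in (2.2) the *light* and the *heavy* factor. The heavy factor is $\mathrm{Id}+O(t)$.

### 2.2. The tree map

Let the $n$ ellipses be the vertices of a tree with root $o$ and parent map $p$, such that $L_k=O(\epsilon L_{p(k)})$. List the vertices $k\ne o$ so that children precede parents. Initially each vertex $k$ carries the pair $(G_k,R_k)$.

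*Step $k$* replaces the pairs carried by $k$ (light) and $p(k)$ (heavy) with the pair $(G'',R'')$ of Lemma 2.1, now carried by $p(k)$. It produces four variables $(\hat G_k,g_k,H_k,\hat h_k)$. The *cluster* $\mathcal C_k$ consists of $p(k)$ and all vertices merged into it, directly or not, up to and including step $k$.

Write the last pair as $\big(\hat G_o,\mathsf Z(h_o)\mathsf X(\hat\iota_o)\mathsf Z(g_o)\big)$ and put $H_o=\hat G_o\cos\hat\iota_o$. At any stage, the length carried by $k$ is
$$G_k+\sum_l(L_l/L_k)H_l,\tag{2.3}$$
summed over the children of $k$ merged so far. Its final value is $\hat G_k$. Finally put $h_k=\hat h_k+g_{p(k)}$ for $k\neq o$.

Running the steps backwards defines the *tree map* from the variables $(\Lambda,G,H,\ell,g,h)$ to phase space. For small $\epsilon$ it is defined on any given compact subset of
$$\Delta=\{1\le\Lambda_j\le\sqrt2,\ |H_j|<G_j<\Lambda_j\}\times\mathbb T^{3n}.$$

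**Proposition 2.2.**

1. *The tree map is real-analytic and injective. It takes values in $\mathcal D(\bar a)$, and the symplectic form becomes*
$$\sum_jL_j(d\Lambda_j\wedge d\ell_j+dG_j\wedge dg_j+dH_j\wedge dh_j).$$
*The sets $\Delta$ and $\mathcal D(\bar a)$ have the same Liouville measure.*
2. *Let $\cos\iota_k=H_k/G_k$, $T_o=\mathsf Z(h_o)\mathsf X(\iota_o)$ and $T_k=T_{p(k)}\mathsf Z(h_k)\mathsf X(\iota_k)$. Then $R_k=T_k\mathsf Z(g_k)+O(\epsilon)$.*
3. *A rotation-invariant function of $(\xi_m)_{m\in\mathcal C_l}$ depends only on the variables with index in $\mathcal C_l$, and not on $H_{p(l)},h_{p(l)}$.*
4. *If $\partial$ is the derivative with respect to a variable of index $m$, then $\partial\xi_k=O(L_m/L_k)$.*

*Proof.* (1) Iterate Lemma 2.1 and use
$$\sum_jL_j\hat G_jdg_j=\sum_jL_jG_jdg_j+\sum_{k\ne o}L_kH_k\,dg_{p(k)} .$$
The ordinary Delaunay variables parametrize almost all of $\mathcal D(\bar a)$ by the same set $\Delta$, with the same form. This gives the equality of measures.

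(2) Each $R_k$ is a product of light and heavy factors, where the final frame of the root counts as a light factor. Up to $O(\epsilon)$, the heavy factors are the identity and $\hat\iota_k=\iota_k$. In the remaining product the angles $g_{p(k)}$ cancel.

(3) For $m\in\mathcal C_l$, the frame $R_m$ is the frame carried by $p(l)$ after step $l$, multiplied by factors from steps inside $\mathcal C_l$. The common frame drops out by invariance. By (2.3), the other factors involve only the variables stated.

(4) We may assume $L_m<L_k$, so that only $R_k$ varies in (2.1). A light factor of $R_k$ comes from a vertex $l$ with $L_l\ge L_k$. A heavy factor comes from a step $l$ with $L_{p(l)}\ge L_k$. Thus $m\ne p(l)$ always, and $m=l$ is possible only for a heavy factor. In that case the derivative is $O(L_m/L_{p(l)})$.

If $m\ne l$, the factor depends on the variables of index $m$ only through the lengths (2.3), whose derivatives are $O(L_m/L_l)$. This gives $O(L_m/L_l)$ for a light factor and $O(L_m/L_{p(l)})$ for a heavy one. All these bounds are $O(L_m/L_k)$. ∎

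## 3. The tree map and the planetary problem

Throughout this section we assume (S1) and (S2). By scaling, we take $\bar a_1=1$.

### 3.1. The Hamiltonian

Put $M_j=m_0+\mu(m_1+\dots+m_j)$, $\mathfrak m_j=m_jM_{j-1}/M_j$ and $\sigma_j=\mu m_j/M_j$. After dividing the momenta and the energy by $\mu$, the Hamiltonian in Jacobi coordinates is
$$\mathcal H=-\sum_j\frac{\mathfrak m_jM_j}{2\bar a_j\Lambda_j^2}+\mu F,\qquad F=\sum_{1\le i<j\le n}F_{ij},$$
$$\mu F_{ij}=-m_j\Big(\frac{\mu m_i}{|w-(1-\sigma_i)x_i|}+\frac{M_{i-1}}{|w+\sigma_ix_i|}-\frac{M_i}{|w|}\Big),\qquad w=x_j+\sum_{i<l<j}\sigma_lx_l .$$
Indeed, $w$ joins the barycentre of the bodies $0,\dots,i$ to body $j$, and the sum over $i$ telescopes. Expansion in Legendre polynomials gives
$$F_{ij}=-\mathfrak m_im_j\sum_{l\ge2}\big[(1-\sigma_i)^{l-1}-(-\sigma_i)^{l-1}\big]\frac{|x_i|^l}{|w|^{l+1}}P_l(\hat x_i\cdot\hat w),$$
where a hat on a vector denotes its direction. So $F_{ij}$ is a rotation-invariant function of $\xi_i,\dots,\xi_j$, of size $O(\bar a_i^2/\bar a_j^3)$.

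We use the tree with root $n$ and
$$p(i)=\min\{j>i:\ \nu_j<\nu_i\},$$
and we perform the steps in order of decreasing $\nu_i$. If $i<k<p(i)$, then $\nu_k>\nu_i$ and $p(k)\le p(i)$. The chain $i+1,p(i+1),\dots$ therefore reaches $p(i)$ through vertices merged before $i$. Consequently *after step $i$, the vertices $i$ and $i+1$ belong to the same cluster.*

Let
$$f_i=-|\xi_i|^2|\xi_{i+1}|^{-3}P_2(\hat\xi_i\cdot\hat\xi_{i+1}),$$
where each $R_k$ in (2.1) is replaced by $T_k\mathsf Z(g_k)$. This function does not depend on $\mu,\bar a,\epsilon$ once the tree is fixed. By Proposition 2.2(2),
$$\mu F_{i,i+1}=\mathcal E_i\big(f_i+O(\epsilon)\big),\qquad \mathcal E_i:=\mu\mathfrak m_im_{i+1}\frac{\bar a_i^2}{\bar a_{i+1}^3}\asymp\mu L_i\nu_i\asymp\mu L_{i+1}\rho_{i+1}.\tag{3.1}$$
Put $\mathcal E_0=\mathcal E_n=0$. By Proposition 2.2(3), $\mathcal H$ does not depend on $H_n,h_n$.

The terms $F_{ij}$ have very different sizes. The next lemma shows that each variable nevertheless feels only the neighbouring interactions at leading order.

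**Lemma 3.1.** *If $\partial$ is the derivative with respect to a variable of index $m$, then*
$$\mu\,\partial F=\mathcal E_m\big(\partial f_m+O(\epsilon)\big)+\mathcal E_{m-1}\big(\partial f_{m-1}+O(\epsilon)\big).$$
*If the variable is $H_m$ or $h_m$, the second term is absent.*

*Proof.* Fix $i<j$, and let $l\in[i,j-1]$ have the least $\nu_l$. Then $i,\dots,j\in\mathcal C_l$. By Proposition 2.2(3), $\partial F_{ij}=0$ unless $m\in\mathcal C_l$.

Suppose $m\in\mathcal C_l$ and $m\ne p(l)$. Then $\nu_l\le\nu_m$. Proposition 2.2(4) gives
$$\partial F_{ij}=O\big((L_m/L_i)\,\bar a_i^2\bar a_j^{-3}\big)=O\big(L_m\bar a_i^{3/2}\bar a_j^{-3}\big).$$
We have $\bar a_i^{3/2}\bar a_j^{-3}\le\nu_l$, with an extra factor $\epsilon$ unless $j=i+1$. Also $\nu_l\le\epsilon\nu_m$ unless $l=m$. So $\mu\,\partial F_{ij}=O(\epsilon\mathcal E_m)$ unless $(i,j)=(m,m+1)$.

Suppose $m=p(l)$. Then $F_{ij}$ does not depend on $H_m,h_m$. Moreover $l\le m-1$ and $\nu_l\le\nu_{m-1}$. We have $\mu F_{ij}=O(\mathcal E_l)$, with an extra factor $\epsilon$ unless $j=i+1$. Also $\mathcal E_l=O(\epsilon\mathcal E_{m-1})$ unless $l=m-1$. So $\mu\,\partial F_{ij}=O(\epsilon\mathcal E_{m-1})$ unless $(i,j)=(m-1,m)$.

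The two exceptional terms are given by (3.1). ∎

### 3.2. The averages

The Lidov–Kozai Hamiltonian of one planet and its mean over $g$ are
$$W=\Lambda^4\big[3\sin^2\iota\,(1-e^2+5e^2\sin^2g)-2-3e^2\big],\qquad \overline W=\Lambda^4\big(1+\tfrac32e^2\big)\big(1-3H^2/G^2\big),$$
where $\cos\iota=H/G$. For a quenched planet $i$ we keep the variables of Section 2 and put $W_i=\overline W$. For a free planet we put $W_i=W$ and pass to action-angle variables of $W$.

Let $W_i'$ and $W_i''$ be the gradient and Hessian of $W_i$ with respect to $H_i$ if $i$ is quenched, and with respect to $(J_i,H_i)$ if $i$ is free. Here $J_i$ is the new action in the following lemma, which is proved in Appendix A.

**Lemma 3.2.** *Outside a closed null set, the phase space of one planet is covered by analytic action-angle charts $(\Lambda,J,H,\tilde\ell,\varphi,\tilde h)$ for $W$. In these charts $G$, $g$, $\ell-\tilde\ell$ and $h-\tilde h$ depend only on $(\Lambda,J,H,\varphi)$. For both kinds of planet, the following functions are non-zero outside a closed null set:*
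$$W_i,\quad\det W_i'',\quad\det\big(W_iW_i''-\tfrac34W_i'W_i'^{\,T}\big),\quad\langle P_2(\cos\iota_i)\rangle,\quad\langle G_i^{-3}P_2(\cos\iota_i)\rangle .$$
*The brackets denote the mean over the angles.*

We drop the tildes. The *secular angles* of planet $k$ are $g_k,h_k$ if it is quenched, and $\varphi_k,h_k$ if it is free. Let $\mathcal A_i$ consist of $\ell_i$, $\ell_{i+1}$, the secular angles of all $k$ with $i<k<p(i)$, and $g_i$ if $i$ is quenched.

**Lemma 3.3.** *The mean of $f_i$ over $\mathcal A_i$ is $\kappa_iW_i$. If $p(i)=i+1$, then $\kappa_i=(2\Lambda_{i+1}G_{i+1})^{-3}$. Otherwise*
$$\kappa_i=(2\Lambda_{i+1})^{-3}\big\langle G_{k_1}^{-3}P_2(\cos\iota_{k_1})\big\rangle\prod_{s>1}\big\langle P_2(\cos\iota_{k_s})\big\rangle ,$$
*where $k_1=i+1,\ k_2=p(k_1),\dots$ is the chain from $i+1$ to $p(i)$, with $p(i)$ omitted.*

*Proof.* The shifts of $\ell$ and $h$ in Lemma 3.2 do not affect means over these angles. For a unit vector $\mathbf u$, the addition formula for Legendre polynomials gives
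$$\frac1{2\pi}\int_0^{2\pi}P_2\big(\mathbf u\cdot\mathsf Z(h)\mathsf X(\iota)\mathbf k\big)\,dh=P_2(\mathbf u\cdot\mathbf k)\,P_2(\cos\iota).\tag{3.2}$$
If $\upsilon$ is the true anomaly, then $|\xi|^{-3}d\ell=(\Lambda G)^{-3}(1+e\cos\upsilon)\,d\upsilon$. The term in $\cos\upsilon$ averages out, because $P_2$ is even. By (3.2) with $\iota=\pi/2$, the mean of $f_i$ over $\ell_{i+1}$ is
$$\tfrac12(\Lambda_{i+1}G_{i+1})^{-3}\,|\xi_i|^2P_2(\hat\xi_i\cdot T_{i+1}\mathbf k).$$
Applying (3.2) to $h_{k_1},h_{k_2},\dots$ in turn replaces $T_{i+1}$ by $T_{p(i)}$ and produces the factors $P_2(\cos\iota_{k_s})$.

The two in-plane components in (2.1) have mean squares $\Lambda^4(1+4e^2)/2$ and $\Lambda^4(1-e^2)/2$, and their product has mean zero. Hence the mean of $|\xi_i|^2P_2(\hat\xi_i\cdot T_{p(i)}\mathbf k)$ over $\ell_i$ is $W/4$. Averaging over the remaining angles gives the result. ∎

## 4. Global Kolmogorov tori

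### 4.1. A multi-scale theorem

Let $d=d_1+d_2$ and let $D\subset\mathbb R^d$ be a closed cube. Fix functions $\phi_b,\varkappa_b$ for $1\le b\le d$, real-analytic and bounded on the complex $s$-neighbourhood $\mathcal U$ of $D\times\mathbb T^d$, with $\inf|\varkappa_b|>0$. Write
$$\nabla_b=(\partial_{I_b},\partial_{\theta_b}),\qquad \varpi_b(I)=\partial_{I_b}\langle\phi_b\rangle ,$$
where $\langle\cdot\rangle$ is the mean over all angles.

**Theorem 4.1.** *Assume that $\det\partial_I\varpi\ne0$ on $D$, and fix $N\geq1$. There are $c=c(d)>0$ and $C,\epsilon_0>0$ with the following property. Let $\epsilon<\epsilon_0$ and $0<\mu\le1$. Let $\mathcal H$ be real-analytic on $\mathcal U$, with symplectic form $\sum_bL_b\,dI_b\wedge d\theta_b$. Let $\lambda_b>0$, put $E_b=L_b\lambda_b$, and suppose:*

- **(A1)** *All $L_b$, the $\lambda_b$ with $b\le d_1$, and the $\lambda_b/\mu$ with $b>d_1$ lie in $[\epsilon^N,\epsilon^{-N}]$. Also $|\mathcal H-\langle\mathcal H\rangle|\le\mu\epsilon^{-N}$.*
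- **(A2)** *$|\nabla_b\mathcal H/E_b-\nabla_b\phi_b|\le\epsilon$ for every $b$.*
- **(A3)** *The mean of $\nabla_b\phi_b$ over the angles $\theta_c$ with $\lambda_c\ge\lambda_b/\epsilon$ is $(\varkappa_b\varpi_b,0)$. The function $\varkappa_b$ depends only on $I$ and on the $\theta_c$ with $\lambda_c\le\epsilon\lambda_b$. If $\epsilon<\lambda_b/\lambda_c<1/\epsilon$, then $\varkappa_b=\varkappa_c$.*

*Then all but a fraction $C\epsilon^c$ of $D\times\mathbb T^d$ lies on real-analytic invariant $d$-tori with Diophantine linear flow. On each torus, $I$ varies by at most $C\epsilon^c$.*

No relation is assumed between the order of the rates $\lambda_b$ and that of the energies $E_b$. The proof is in Section 5.

### 4.2. Proof of Theorem B

There are finitely many possibilities for the order of the $\nu_j$ and the set of quenched planets. Fix one. Discarding $(H_n,h_n)$ leaves $d=3n-1$ pairs of variables. We give a pair of index $j$ the weight $L_j$ and the following data, with the $d_1=n$ Keplerian pairs first.

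| pair $b$ | $E_b$ | $\phi_b$ | order of $\lambda_b$ |
|---|---|---|---|
| $(\Lambda_j,\ell_j)$ | $\mathfrak m_jM_j/\bar a_j$ | $-1/(2\Lambda_j^2)$ | $\Omega_j$ |
| $(H_j,h_j)$, $j<n$; $(J_j,\varphi_j)$, $j$ free | $\mathcal E_j$ | $f_j$ | $\mu\nu_j$ |
| $(G_j,g_j)$, $j$ quenched | $\mathcal E_{j-1}$ | $f_{j-1}$ | $\mu\rho_j$ |

We check the hypotheses of Theorem 4.1 with $\epsilon^{1/2}$ in place of $\epsilon$, which absorbs the constants.

*Condition (A1)* follows from (S1), with a larger $N$, since $F=O(1)$.

*Condition (A2)* follows from Lemma 3.1. Indeed, $\mathcal E_{j-1}=O(\epsilon\mathcal E_j)$ if $j$ is free, $\mathcal E_j=O(\epsilon\mathcal E_{j-1})$ if $j$ is quenched, and both are $O(\epsilon/\bar a_j)$. The change of variables in Lemma 3.2 mixes only derivatives with the same index and preserves $\Lambda_j$. The Keplerian part therefore contributes only to the first row of the table.

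*Condition (A3).* This is trivial for the first row. For the second row, (S1) and (S2) show that every angle of $\mathcal A_j$ has rate at least a constant times $\mu\nu_j/\epsilon$. By Lemma 3.3, the mean $\kappa_jW_j$ depends on no angle unless $p(j)=j+1$ and $j+1$ is free. This exception is the case $\rho_{j+1}<\nu_{j+1}<\nu_j$. There we take
$$\varkappa_b=G_{j+1}^{-3}/\langle G_{j+1}^{-3}\rangle ,$$
which depends on the single slower angle $\varphi_{j+1}$. By (S2) and (S3), the only rates not separated from $\lambda_b$ belong to the pairs of planet $j$ in the second row, and these have the same $\varkappa_b$.

For the third row, $\nu_{j-1}>\rho_j>\nu_j$, so $p(j-1)=j$. The angles of $\mathcal A_{j-1}$ are faster than $g_j$, and the mean $(2\Lambda_jG_j)^{-3}W_{j-1}$ depends on no angle. Outside the exception above we take $\varkappa_b=1$.

*Non-degeneracy.* The Keplerian rows of $\partial_I\varpi$ are diagonal and non-zero. Let $X_i$ be the set of actions $I_b$ with $\phi_b=f_i$. Besides the $\Lambda$'s and $X_i$, the function $\langle f_i\rangle=\langle\kappa_i\rangle W_i$ can depend only on:

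- $G_i\in X_{i-1}$, if $i$ is quenched;
- the actions of a planet $k$ with $i<k<p(i)$, which lie in $X_k$ or, for quenched $k$, in $X_{k-1}$;
- the actions $J_{i+1},H_{i+1}\in X_{i+1}$, if $p(i)=i+1$ is free.

In each case the extra action belongs to some $X_l$ with $\mathcal E_l>\mathcal E_i$. Ordering the sets $X_i$ by $\mathcal E_i$ therefore makes $\partial_I\varpi$ block triangular.

If $i+1$ is free, the diagonal block of $X_i$ is $\langle\kappa_i\rangle W_i''$. If $i+1$ is quenched, it is a non-zero multiple of the Hessian of $G_{i+1}^{-3}W_i$ with respect to $X_i$. The Schur complement of the entry $12G_{i+1}^{-5}W_i$ in this Hessian is
$$G_{i+1}^{-3}\big(W_i''-\tfrac34W_i'W_i'^{\,T}/W_i\big).$$
By Lemma 3.2, $\det\partial_I\varpi\ne0$ on an open subset of $\Delta$ of full measure.

Cover all but a fraction $\eta/2$ of $\Delta$ by finitely many disjoint sets of the form (closed cube of actions)$\,\times\,\mathbb T^{3n}$ inside this subset. They can be chosen independently of $\mu,\bar a,\epsilon$. Apply Theorem 4.1 to each, with $(H_n,h_n)$ constant. Proposition 2.2(1) then gives $\operatorname{dens}\mathcal D(\bar a)\ge1-\eta$ for small $\epsilon$. ∎

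### 4.3. Proof of Theorem A

The Liouville measure projects to a multiple of $\prod_ja_j^{1/2}da_j$. Put $t_n=a_n$ and $t_j=a_j/(\alpha a_{j+1})$. Then $\mathcal D_\alpha$ corresponds to $t\in(0,1]^n$, with normalized measure proportional to $\prod_jt_j^{3j/2-1}dt_j$. This does not depend on $\alpha$ or $\mu$.

So all but an arbitrarily small fraction of $\mathcal D_\alpha$ is covered by finitely many boxes $\mathcal D(\bar a)$ with $\bar a_j=c_j\alpha^{n-j}$. The constants $c_j$, and the ratios of the measures of the boxes to that of $\mathcal D_\alpha$, are independent of $\alpha$ and $\mu$. Each box satisfies (S1)–(S3) with $\epsilon=\alpha^{1/3}$ and $N=4$, so Theorem B applies. ∎

### 4.4. Proof of Theorem C

As in §4.3, it suffices to treat boxes with $\bar a_v=c_v\alpha^{\operatorname{depth}v}$. From now on "vertex" means inner vertex. Let $M_v$ be the total mass of $v$, and $\mathfrak m_v$ the reduced mass of its two branches.

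The Hamiltonian is a sum of Kepler terms plus $\sum_wF_w$, where $F_w$ is the interaction of the two branches of $w$ less its Kepler part (see [10]). Use the tree map with $p(v)=v^+$, deeper vertices first, and $\epsilon=\alpha^{1/2}$. Define $f_u$ as in §3.1, with $u^+$ in place of $i+1$. The multipole expansion gives
$$F_w=\sum_{u^+=w}\mathcal E_u\big(f_u+O(\epsilon)\big),\qquad\mathcal E_u=\mathfrak m_u(M_w-M_u)\,\bar a_u^2/\bar a_w^3 .\tag{4.1}$$
Siblings have $\mathcal E_u$ in a fixed ratio. By Proposition 2.2(3), $F_w$ depends only on the variables of the subtree of $w$, and not on $H_w,h_w$.

Let $v$ lie strictly below $w$. Varying $x_v$ moves the two branches of $v$ and fixes their barycentre. So $\partial F_w/\partial x_v$ is a tidal force, and $\nabla_{\xi_v}F_w=O(\bar a_v^2/\bar a_w^3)$.

Let $\partial$ be a derivative of index $m$, and let $w$ be a proper ancestor of $m^+$. Proposition 2.2(4) and (4.1) give
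$$\partial F_w=O\Big(L_m\max_{v\text{ below }w}\bar a_v^{3/2}\bar a_w^{-3}\Big)=O(\alpha^{3/2}\mathcal E_m).$$
The terms $w=m$ and $w=m^+$ are given by (4.1), and in the latter only $f_m$ depends on the variables of index $m$. Thus Lemma 3.1 holds, with $\mathcal E_{m-1}f_{m-1}$ replaced by $\sum_{u^+=m}\mathcal E_uf_u$.

Call a vertex quenched if it has a child, and free otherwise. For the pair $(G_w,g_w)$ of a quenched vertex take $E_b=\sum_{u^+=w}\mathcal E_u$ and $E_b\phi_b=\sum_{u^+=w}\mathcal E_uf_u$. At depth $k$, the three rates of the table are of order $\alpha^{-3k/2}$, $\alpha^{3-3k/2}$ and $\alpha^{2-3k/2}$. Every parent is quenched, so (A1)–(A3) follow as in §4.2, with $\mu=1$ and all $\varkappa_b=1$.

The matrix $\partial_I\varpi$ is block triangular by depth. Up to row factors, the block of $w$ is the Hessian of $G_w^{-3}\sum_{u^+=w}\mathcal E_uW_u$. Its determinant is a non-zero multiple of
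$$\prod_u\det W_u''\cdot\sum_u\mathcal E_u\big(12W_u-9\,W_u'^{\,T}(W_u'')^{-1}W_u'\big).$$
By Lemma 3.2, each summand is non-zero almost everywhere. It is homogeneous of degree four in the actions of $u$, and different summands involve different variables. So the sum, being analytic, is non-zero almost everywhere. We conclude as in §4.2. ∎

## 5. Proof of the multi-scale theorem

Constants $C$ may depend on the fixed data and on an integer $N'$ chosen in §5.4. We take $\epsilon$ small in terms of these.

### 5.1. Groups of rates and non-resonant cubes

Let $q$ be the absolute constant of Lemma 5.1 below, and put $\beta=1/\big(2(q+1)(d+2)\big)$.

Arrange the $\lambda_b$ in decreasing order. One of the $d$ intervals $\big(\epsilon^{(\beta/d)^j},\epsilon^{(\beta/d)^{j+1}}\big]$, $0\le j<d$, contains none of the $d-1$ ratios of a term to its predecessor. Replace $\epsilon$ by the left endpoint of this interval. The hypotheses persist, with a larger $N$.

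Put $r=\epsilon^\beta$. The indices now fall into groups $B_1,\dots,B_{l_0}$. Within a group the rates differ by a factor at most $1/r$. Each rate of $B_{l+1}$ is at most $\epsilon$ times each rate of $B_l$. By (A3), $\varkappa_b$ is the same for all $b$ in a group.

Put $\tau=d+1$ and tile $D$ by cubes $Q$ of side between $r$ and $2r$. Keep those containing a point $I^0$ such that
$$\Big|\sum_bk_b\lambda_b\varpi_b(I^0)\Big|\ge r^{1/2}|k|^{-\tau}\max_{k_b\ne0}\lambda_b\qquad\text{for all }k\in\mathbb Z^d\setminus\{0\}.\tag{5.1}$$
Each $k$ excludes a slab of width at most $2r^{1/2}|k|^{-\tau}$ for $\varpi$. Since $\varpi$ is a local diffeomorphism, the discarded cubes have total measure $O(r^{1/2})$.

Fix a remaining cube. We work on the domains
$$\mathcal W_t=\{\operatorname{dist}(I,Q)<tr,\ |\operatorname{Im}\theta|<ts\},\qquad \tfrac12\le t\le1 .$$
We shall decrease $t$ a bounded number of times, by a fixed amount each time. We write $X\preceq Y$ if $X\le Cr^{-j}Y$ for an absolute integer $j$, where $X$ may be computed after such a decrease.

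### 5.2. One averaging step

Fix a group $B$. Let $B^-$ and $B^+$ be the unions of the faster and of the slower groups. Put $\lambda=\max_{c\in B}\lambda_c$, and let $\varkappa$ be the common $\varkappa_c$ for $c\in B$. All functions in this subsection are independent of $\theta_{B^-}$. Define
$$|f|_0=\frac{\sup|f|}{\mu\epsilon^{-N}},\qquad|f|_b=\frac{\sup|\nabla_bf|}{E_b}\quad(1\le b\le d),$$
$$\|f\|=\max_{0\le b\le d}|f|_b,\qquad\|f\|_*=\max_{c\in B\cup B^+}\frac{\lambda_c}{\lambda}|f|_c .$$
Thus $\|f\|_*\le\|f\|$, and $\lambda\|f\|_*$ bounds the components in $B\cup B^+$ of the Hamiltonian vector field of $f$. The Poisson bracket is the sum over $c\in B\cup B^+$ of
$$\{f,g\}_c=L_c^{-1}(\partial_{\theta_c}f\,\partial_{I_c}g-\partial_{I_c}f\,\partial_{\theta_c}g).$$
Cauchy's inequality, applied to $\nabla_bf$ and $\nabla_bg$ (to $g$ when $b=0$), gives
$$|\{f,g\}_c|_b\preceq\lambda_c\big(|f|_b|g|_c+|f|_c|g|_b\big)\quad(b\ge1),\qquad|\{f,g\}_c|_0\preceq\lambda_c|f|_c|g|_0.\tag{5.2}$$

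**Lemma 5.1.** *Let $\mathcal N$ be independent of $\theta_B$, with*
$$|\mathcal N|_b\le C\quad(b\ge1),\qquad|\partial_{I_c}\mathcal N/E_c-\varkappa\varpi_c|\le C\epsilon^{1/2}\quad(c\in B).$$
*Let $P$ have mean zero over $\theta_B$, with $\|P\|\le C$ and $\|P\|_*\le\epsilon^{1/2}$. Then there is a real-analytic symplectic map $\Phi$ with $(\mathcal N+P)\circ\Phi=\mathcal N+R$ and*
$$\|R\|\le Cr^{-q}(\epsilon+\|P\|_*)\|P\| ,$$
*where $q$ is an absolute constant. The map $\Phi$ fixes $I_{B^-}$ and moves the variables of $B\cup B^+$ by at most $Cr^{-q}\|P\|_*$. It translates $\theta_{B^-}$ by a function of the other variables, bounded by $Cr^{-q}\epsilon^{-2N}\|P\|_*$.*

*Proof.* For $c\in B$ put
$$\omega_c=L_c^{-1}\partial_{I_c}\mathcal N=\lambda_c\big(\varkappa\,\varpi_c(I^0)+O(r)\big).$$
Let $K=\log^2\epsilon$. For $k\in\mathbb Z^B$ with $0<|k|\le K$, (5.1) gives
$$|k\cdot\omega|\ge\big(C^{-1}r^{1/2}K^{-\tau}-CKr\big)\max_{k_c\ne0}\lambda_c\ge r^2\lambda .$$
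There are at most $1/r$ such $k$. Let $P^{\le}$ be the corresponding part of the Fourier series of $P$ in $\theta_B$. On a smaller strip, $\|P-P^\le\|\le\epsilon\|P\|$. Define
$$\chi=\sum_{0<|k|\le K}\frac{P_k}{\mathrm i\,k\cdot\omega}\,e^{\mathrm ik\cdot\theta_B}.$$

When $\nabla_b$ falls on a divisor, it produces the terms $k_cP_k\,L_c^{-1}\partial_{I_c}\nabla_b\mathcal N/(k\cdot\omega)^2$. Here $|\partial_{I_c}\nabla_b\mathcal N|\preceq E_b$. Also $\mathrm ik_cP_k$ is a Fourier coefficient of $\partial_{\theta_c}P$, so
$$|k_cP_k\,e^{\mathrm ik\cdot\theta_B}|\le L_c\lambda\|P\|_*.\tag{5.3}$$
The weights $L_c$ cancel, and $\lambda|\chi|_b\preceq|P|_b+\|P\|_*$ for $b\ge1$. Clearly $\lambda|\chi|_0\preceq|P|_0$. Hence
$$\lambda\|\chi\|\preceq\|P\|,\qquad\lambda\|\chi\|_*\preceq\|P\|_*.\tag{5.4}$$

Let $\Phi^t$ be the flow of $\chi$, and $\Phi=\Phi^1$. For $0\le t\le1$, it moves the variables of $B\cup B^+$ by $\preceq\|P\|_*$, which is much less than $r$. By (5.3) and (A1), $\sup|\chi|\preceq\epsilon^{-N}\|P\|_*$. This bounds the velocities $L_b^{-1}\partial_{I_b}\chi$ of the angles $\theta_{B^-}$ as claimed.

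Next we estimate compositions. Let $\partial$ be a derivative of index $b$. For $c\in B\cup B^+$ put $z_c=(I_c,\theta_c)$ and $Y_c=L_c\,\partial(z_c\circ\Phi^t-z_c)$. With $\mathbb J$ the standard symplectic $2\times2$ matrix, the variational equation reads
$$\dot Y_c=\mathbb J\nabla_c\partial\chi+\sum_{c'\in B\cup B^+}\mathbb J\,\nabla_c\nabla_{c'}\chi\;L_{c'}^{-1}Y_{c'} .$$
The first term is $\preceq E_b|\chi|_b$. The coefficients of the $Y_{c'}$ are $\preceq\lambda\|\chi\|_*$, hence at most $1$. By Gronwall's inequality, $|Y_c|\preceq E_b|\chi|_b$. The chain rule now gives
$$|\partial(f\circ\Phi^t)-(\partial f)\circ\Phi^t|\preceq\lambda\|f\|_*E_b|\chi|_b .$$
Together with (5.4) and Cauchy's inequality, this yields
$$\|f\circ\Phi^t-f\|\preceq\|P\|_*\|f\|+\|f\|_*\|P\|,\qquad\|f\circ\Phi^t\|\preceq\|f\|.\tag{5.5}$$

Finally, $\{\mathcal N,\chi\}=-P^\le+S$ with $S=\sum_{c\in B^+}\{\mathcal N,\chi\}_c$. Therefore
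$$R=P-P^\le+\int_0^1\Big[P^\le-P^\le\circ\Phi^t+\big(S+\{P,\chi\}\big)\circ\Phi^t\Big]dt .$$
Since $\lambda_c\le\epsilon\lambda$ for $c\in B^+$, (5.2) and (5.4) give
$$\|S\|\preceq\epsilon\|P\|,\qquad\|\{P,\chi\}\|\preceq\|P\|_*\|P\| .$$
Now (5.5) gives the bound on $R$. ∎

### 5.3. Normalization of all the angles

Put $\delta_l=\epsilon r^{-(q+1)l}$, so that $\delta_{d+2}=\epsilon^{1/2}$. We construct Hamiltonians $\mathcal H_1=\mathcal H,\ \mathcal H_2,\dots,\mathcal H_{l_0+1}$. Each $\mathcal H_l$ is independent of the angles of $B^-=B_1\cup\dots\cup B_{l-1}$, and
$$\|\mathcal H_l-\langle\mathcal H\rangle_{B^-}\|\le\delta_l,\tag{5.6}$$
where a subscript indicates the angles averaged.

Given $\mathcal H_l$, take $B=B_l$, $\mathcal N=\langle\mathcal H_l\rangle_B$ and $P=\mathcal H_l-\mathcal N$. By (A1), (A2) and (5.6), $\|P\|\le C$ and $|\mathcal N|_b\le C$ for $b\ge1$. By (A3),
$$\nabla_c\mathcal H_l/E_c=(\varkappa\varpi_c,0)+O(\delta_l)\qquad(c\in B),$$
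and $\varkappa\varpi_c$ is independent of $\theta_B$. Hence $|P|_c=O(\delta_l)$ for $c\in B$. For $c\in B^+$ we have $(\lambda_c/\lambda)|P|_c=O(\epsilon)$. Thus $\|P\|_*=O(\delta_l)$, and Lemma 5.1 gives a remainder with $\|R\|\le Cr^{-q}\delta_l$.

Add $\langle R\rangle_B$ to $\mathcal N$ and repeat with $R-\langle R\rangle_B$ in place of $P$. From now on $\|P\|_*\le\|P\|\le\delta_{l+1}$, so each step multiplies $\|P\|$ by at most $\delta_{l+2}\le\epsilon^{1/2}$. The total change of $\mathcal N$ has norm at most $Cr^{-q}\delta_l$, so the hypotheses of the lemma persist. After $2N'$ further steps we have
$$\mathcal H_l\circ\Phi_l=\mathcal H_{l+1}+P^{(l)},\qquad|P^{(l)}|\le\mu\epsilon^{N'-N},$$
and (5.6) holds for $l+1$.

The map $\Phi_l$ moves the actions by $O(\epsilon^{1/2})$. It may move the angles already eliminated by much more. However, these translations add up within one stage, so $|\Phi_l-\mathrm{id}|\le\epsilon^{-2N}$. By Cauchy's inequality, $\Phi_l$ has Lipschitz constant at most $\epsilon^{-2N-1}$.

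Put $\varrho=\epsilon^{d(2N+1)+1}$, which does not depend on $N'$. The maps $\Phi_l$ are real on real points. So on the complex $\varrho$-neighbourhood of $Q\times\mathbb T^d$, all the compositions $\Phi_l\circ\dots\circ\Phi_{l_0}$ are defined and take values in $\mathcal W_{1/2}$. With $\Phi=\Phi_1\circ\dots\circ\Phi_{l_0}$ and $\mathsf h=\mathcal H_{l_0+1}$, we get on this neighbourhood
$$\mathcal H\circ\Phi=\mathsf h(I)+\mathsf f(I,\theta),\qquad|\mathsf f|\le d\mu\epsilon^{N'-N}.\tag{5.7}$$

By (5.6) and (A2), $\hat\omega_b:=\partial_{I_b}\mathsf h/E_b=\varpi_b+O(\epsilon^{1/2})$ on $\mathcal W_{1/2}$. Therefore, on the $r/4$-neighbourhood of $Q$,
$$\partial_I\hat\omega=\partial_I\varpi(I^0)+O(r+\epsilon^{1/2}/r).$$
So $\hat\omega$ is a diffeomorphism there, and its Jacobian and inverse Jacobian are bounded.

### 5.4. The KAM step

We use the two-scale theorem of Chierchia and Pinzari [2, Proposition 3]. It is restated in [18, Ch. 4] as the case of two scales of the Multi-scale KAM Theorem. Here the symplectic form is the standard one, $\tau=d+1$, and subscripts on sets denote complex neighbourhoods.

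**Theorem 5.2** ([2]). *Let $\mathbf Q\subset\mathbb R^{d_1}\times\mathbb R^{d_2}$ be a box, $\gamma_1\ge\gamma_2>0$ and $0<5s_0<1$. Let $\mathsf h+\mathsf f$ be real-analytic on $\mathbf Q_{\varrho_0}\times\mathbb T^d_{5s_0}$, where $\mathsf h$ depends only on the actions. Suppose that $\partial\mathsf h$ is a diffeomorphism of $\mathbf Q_{\varrho_0}$, with Jacobian $U$, and let $U_2$ consist of the last $d_2$ rows of $U$. Choose $\mathsf M_1\ge\mathsf M_2$, $\bar{\mathsf M}$ and $\mathsf E$ with*
$$\mathsf M_1\ge\|U\|,\quad\mathsf M_2\ge\|U_2\|,\quad\bar{\mathsf M}\ge\|U^{-1}\|,\quad\mathsf E\ge\sum_k\sup|\mathsf f_k|\,e^{5s_0|k|}.$$
*Put $\mathsf L=\max\{\bar{\mathsf M},\mathsf M_1^{-1},\mathsf M_2^{-1}\}$ and*
$$\mathsf K=\frac6{s_0}\max\Big\{1,\log\frac{\gamma_1^2}{\mathsf E\,\mathsf M_1^2\mathsf L}\Big\},\qquad\hat\varrho=\min\Big\{\varrho_0,\ \frac{\gamma_1}{3\mathsf M_1\mathsf K^{\tau+1}},\ \frac{\gamma_2}{3\mathsf M_2\mathsf K^{\tau+1}}\Big\}.$$
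*Let $\mathbf Q_*$ be the set of points of $\mathbf Q$ where, for all $k=(k',k'')\ne0$,*
$$|k\cdot\partial\mathsf h|\ge\gamma_1|k|^{-\tau}\ \text{ if }k'\ne0,\qquad|k\cdot\partial\mathsf h|\ge\gamma_2|k|^{-\tau}\ \text{ if }k'=0 .$$
*There is $\hat c=\hat c(d)$ such that the following holds if $\hat c\,\mathsf E\mathsf L<\hat\varrho^2$. Each point of $\mathbf Q_*$ gives a real-analytic invariant torus in $\mathbf Q_{\varrho_0}\times\mathbb T^d$ with the same frequency, whose actions stay within $2\hat\varrho$ of that point. The part of $\mathbf Q\times\mathbb T^d$ outside these tori has measure at most*
$$C(d)\big(\operatorname{meas}(\mathbf Q\setminus\mathbf Q_*)+\operatorname{meas}(\operatorname{Re}\mathbf Q_{\varrho_0}\setminus\mathbf Q)\big).$$

Apply this to (5.7) in the standard actions $L_bI_b$, with $\mathbf Q$ the image of $Q$. Then
$$U=\operatorname{diag}(\lambda_b)\,\partial_I\hat\omega\,\operatorname{diag}(L_b^{-1}).$$
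With $A=\epsilon^{-2N-1}$, condition (A1) allows the choices
$$\mathsf M_1=A,\quad\mathsf M_2=\mu A,\quad\bar{\mathsf M}=A/\mu,\quad\gamma_1=\epsilon^{N+1},\quad\gamma_2=\mu\gamma_1,$$
$$\varrho_0=\epsilon^N\varrho,\quad s_0=\varrho/10,\quad\mathsf E=\mu\,\epsilon^{N'-N-1}\varrho^{-d}.$$
The quantities $\mathsf E\mathsf L$, $\mathsf K$ and $\hat\varrho$ do not depend on $\mu$. Since $\mathsf K\le C\varrho^{-1}|\log\epsilon|$, we have $\mathsf E\mathsf L/\hat\varrho^2\le\epsilon^{N'-C_0}$ with $C_0$ independent of $N'$. Fixing $N'>C_0$ verifies the smallness condition.

Each $k$ excludes a slab of width at most $2\epsilon|k|^{-\tau}$ for $\hat\omega$. So $\mathbf Q\setminus\mathbf Q_*$ has relative measure $O(\epsilon/r)$. The boundary layer has relative measure $O(\varrho/r)$.

On real points, $\Phi$ is injective, preserves volume and moves the actions by $O(\epsilon^{1/2})$. The images of the tori therefore fill all but a fraction $O(\epsilon^{1/2}/r)$ of $Q\times\mathbb T^d$. Summing over the cubes, the total defect is $O(r^{1/2})$. This proves Theorem 4.1, with $c=\frac\beta2(\beta/d)^{d-1}$ in terms of the original $\epsilon$. ∎

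## Appendix A. Non-degeneracy of the Lidov–Kozai motion

We prove Lemma 3.2.

For a quenched planet, write $\overline W=A(1-3x^2)$ with $x=H/G$ and $A>0$ independent of $H$. Then
$$\overline W''=-6A/G^2,\qquad\overline W\,\overline W''-\tfrac34\overline W'^{\,2}=-A^2(6+9x^2)/G^2 .$$
The other three functions vanish only where $3x^2=1$.

For a free planet, homogeneity allows us to take $\Lambda=1$. Then
$$W=1-3H^2-3u,\qquad u=(1-G^2)\big(2-5(1-H^2/G^2)\sin^2g\big).$$

*The phase portrait.* Fix $0<|H|<1$ and consider the cylinder $|H|<G<1$. On its two boundary circles, $u=2(1-H^2)$ and $u=0$.

Where $u>0$ we have $\partial_Gu<0$. So each level $0<u<2(1-H^2)$ is a graph over the $g$-circle.

The set $u<0$ is non-empty exactly when $H^2<3/5$. Its only critical points are two non-degenerate minima, at $\cos g=0$ and $G^2=\sqrt{5/3}\,|H|$. Its sublevel sets are compact, so each negative level above the minimum consists of two ovals.

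Letting $H$ vary, we obtain six connected regions fibred by closed curves: two of circulation and four of libration. Their complement is a closed null set. In each region put $J=\frac1{2\pi}\oint G\,dg$. The Liouville–Arnold construction, with generating function $\Lambda\ell+Hh+\int G\,dg$, gives the charts of the lemma.

The five functions of the lemma are analytic in $(u,H)$. It suffices to show that none of them vanishes identically on a region.

*The limit at the separatrix.* Let $[H_0,H_1]$ be an interval inside $0<H^2<1/3$. Each region contains the curves with $H\in[H_0,H_1]$ and $0<\pm u\le u_1$, for suitable signs and small $u_1$. In the canonical variables $(X,Y)=\sqrt{2(1-G)}\,(\cos g,\sin g)$, the function $u$ is analytic at the origin, and
$$u=2X^2-(3-5H^2)Y^2+O\big((X^2+Y^2)^2\big).$$
The level $u=0$ is a figure eight whose only critical point is this saddle. As $u\to0$, the period $T$ tends to infinity, while the time spent outside any fixed neighbourhood of the saddle stays bounded. Time averages of continuous functions therefore tend to their values at the saddle, uniformly in $H$.

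It follows that
$$W\to1-3H^2>0,\qquad\langle P_2(\cos\iota)\rangle\to P_2(H)\ne0,\qquad\langle G^{-3}P_2(\cos\iota)\rangle\to P_2(H).$$
The frequency $\partial_JW=\pm2\pi/T$ is non-zero and tends to $0$. The frequency $\partial_HW(J,H)$ is the time average of $\dot h=\partial_HW(G,g,H)$, so it tends to $-6H$.

*The two determinants.* Let $\psi(w)=w$ or $\psi(w)=w^{1/4}$. The Hessian of $\psi(W)$ in $(J,H)$ is $W''$ in the first case, and a non-zero multiple of $WW''-\frac34W'W'^{\,T}$ in the second.

Regard the gradient of $\psi(W)$ in $(J,H)$ as a map on the rectangle $0\le\pm u\le u_1$, $H_0\le H\le H_1$. It extends continuously to $u=0$, with value
$$\Big(0,\ \frac{d}{dH}\psi(1-3H^2)\Big).$$
The second component is not constant, so we may choose $H_0,H_1$ where it takes different values. For small $u_1$, its ranges on the sides $H=H_0$ and $H=H_1$ are then disjoint intervals. The first component vanishes on the side $u=0$. It has constant sign and is bounded away from zero on the opposite side.

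By the Poincaré–Miranda theorem, the image of the map contains an open rectangle. By Sard's theorem, its Jacobian cannot vanish identically. Since $(u,H)\mapsto(J,H)$ is a local diffeomorphism, neither determinant vanishes identically. ∎
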